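\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newcommand{\tp}{\otimes}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
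\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Vect}{Vec}

\begin{document}
\title{Braided module categories over quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the simple braided module categories, which are the categorical
solutions of the reflection equation, over the category of finite-dimensional
$U_q(\g)$-modules, for every semisimple $\g$ and generic $q$. They are
parametrized by a point of the maximal torus modulo the extended affine Weyl
group, together with data attached to a Kazhdan--Lusztig cell. The semisimple
ones are listed explicitly. For $GL(n)$, the simple ones correspond to the
semistable bundles of rank $n$ and degree $0$ on the curve $\C^\times/q^{2\Z}$.
\end{abstract}

\section{Introduction}
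Let a braided tensor category $\cC$, with braiding $c$, act on the left on a
category $\cM$. A {\em braiding} on $\cM$ is a natural automorphism
$\kappa_{V,X}$ of $V\tp X$, for $V\in\cC$ and $X\in\cM$, such that
\begin{equation}\label{br}
\kappa_{V,V'\tp X}=c_{V',V}\,\kappa_{V,X}\,c_{V,V'},\qquad
\kappa_{V,V'\tp X}\,\kappa_{V',X}=\kappa_{V\tp V',X}\,c_{V',V}\,c_{V,V'}.
\end{equation}
Identity factors and associativity constraints are omitted. For $V=V'$, the
first relation and naturality give the reflection equation (RE)
$$
c\,\kappa_2\,c\,\kappa_2=\kappa_2\,c\,\kappa_2\,c,\qquad \kappa_2=1\tp\kappa_{V,X}.
$$
Thus a braided module category records a solution of the RE, all solutions
obtained from it by dressing with R-matrices, and the intertwiners between
them. The notion is due to tom Dieck and H\"aring-Oldenburg, Enriquez, and
Brochier, \cite{tDHO,En,Br}; some versions differ from (\ref{br}) by a ribbon
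twist. It yields invariants of links in a solid torus. By \cite{BBJ}, it also
governs equivariant algebras with a quantum moment map, such as the quantized
conjugacy classes of \cite{DM}.

We take for $\cC$ the category of finite-dimensional $U_q(\g)$-modules.
Examples then come from several sources. For $gl(n)$, Mudrov found all
numerical solutions of the RE, \cite{M1}, and each invertible one generates a
braided module category. Others arise from inner quantum symmetric pairs
\cite{BK,Ko}, from cyclotomic Knizhnik--Zamolodchikov equations
\cite{En,DNTY}, and from highest weight modules \cite{M2}. The classification
results known to us restrict the rank, the fusion rules, or the type of $\g$.
Semisimple module categories, without a braiding, are described for $sl(2)$ in
\cite{EO}, and in type $A$ for the fusion rules of the full flag manifold in
\cite{Ho}. Irreducible operator solutions of the RE are classified in the
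finite-dimensional case for $gl(2)$, \cite{Eb}, and in the bounded self-adjoint
case for $gl(n)$, \cite{Mo}.

Here we classify all simple braided module categories, for every $\g$ and with
no assumption on the fusion rules. We show that they are the same as simple
module categories over Soergel bimodules of an integral Weyl group, extended
by a finite group of diagram automorphisms. Simple module categories over
Soergel bimodules were determined in \cite{MM,MMMTZ}. Our reduction carries
the methods of Bernstein--Gelfand \cite{BG}, Soergel \cite{S1,S2}, and Fiebig
\cite{Fi} over to arbitrary central characters of a quantum group. It leaves a
$3$-cocycle undetermined, similar to the one met in \cite{LY}. We prove that
this cocycle is trivial by comparing the dynamical Weyl group with the
normalizer of a maximal torus.

\section{Result}
Let $G$ be a simply connected complex semisimple group, or $GL(n)$. Denote by
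$T$ a maximal torus, by $\La$ its character lattice, by $\Phi\supset\Phi^+$
the roots, and by $W$ the Weyl group. We view $t\in T$ as a homomorphism
$\La\to\C^\times$. Short roots have $(\al,\al)=2$, and for $GL(n)$ the form is
the standard one on $\Z^n$. Fix a transcendental $q\in\C$ and a logarithm of
$q$, and put $q_\al=q^{(\al,\al)/2}$. From now on $\cC$ is the braided category
of finite-dimensional $U_q(\g)$-modules with weights in $\La$.

Module categories are assumed to be $\C$-linear, additive, and idempotent
complete, with finite-dimensional spaces of morphisms. An {\em ideal} of a
module category is a two-sided ideal of morphisms that is stable under the
action. A non-zero module category is {\em simple} if it has no proper
non-zero ideal. A semisimple module category is simple exactly when it is
indecomposable.

For $\la\in\La\tp\Q$ define $q^{2\la}\in T$ by
$\gamma\mapsto q^{2(\la,\gamma)}$. The group $\widehat W=W\ltimes\La$ acts on
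$T$, with $\nu\in\La$ multiplying by $q^{2\nu}$. For $t\in T$ put
$$
\Phi_t=\{\al\in\Phi\mid t(\al)\in q_\al^{2\Z}\},\qquad
\Om_t=\{w\in W\mid wt\in tq^{2\La},\ w\Phi_t^+=\Phi_t^+\},
$$
where $\Phi_t^+=\Phi_t\cap\Phi^+$. The set $\Phi_t$ is a root system; let $W_t$
be its Weyl group. These objects depend only on the coset $tq^{2\La}$, whose
stabilizer in $W$ is $W_t\rtimes\Om_t$.

Let $C$ be the coinvariant algebra of $W_t$. The category $\cS_t$ of (ungraded)
Soergel bimodules is the monoidal category of $C$-bimodules generated, under
sums and summands, by $B_s=C\tp_{C^s}C$, where $s$ runs over the simple
reflections of $W_t$. The group $\Om_t$ acts on $C$ and hence on $\cS_t$.

A simple module category over $\cS_t$ is generated by any non-zero object, so
it is a simple transitive $2$-representation in the sense of \cite{MM}. By
\cite{MMMTZ}, these correspond to pairs consisting of a two-sided cell
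$\mathbf c$ of $W_t$ and an indecomposable semisimple module category over
Lusztig's asymptotic category of $\mathbf c$. The latter is Morita equivalent
to the category of vector spaces graded by Lusztig's finite group
$\mathcal G_{\mathbf c}$, \cite{BFO}. The associator is trivial unless
$\mathbf c$ involves one of the three exceptional cells in types $E_7$ and
$E_8$, \cite{Os}. Apart from these cells, the list therefore consists of the
triples
\begin{equation}\label{list}
(\mathbf c,H,\psi),\qquad H\subset\mathcal G_{\mathbf c},\quad
\psi\in H^2(H,\C^\times),
\end{equation}
up to conjugacy. The cell $\{1\}$ gives the {\em trivial} module category
$\Vect$, on which all $B_s$ act by zero.

\begin{definition}
An {\em admissible triple} $(t,\Gamma,\cN)$ consists of a coset
$t\in T/q^{2\La}$, a subgroup $\Gamma\subset\Om_t$, and a simple module category
$\cN$ over $\cS_t$ with an extension of the action to $\cS_t\rtimes\Gamma$. Two
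triples are {\em equivalent} if some $w\in W$ with $wt=t'$ and
$w\Phi_t^+=\Phi_{t'}^+$ carries $\Gamma$ to $\Gamma'$ and $\cN$ to a module
category equivalent to $\cN'$.
\end{definition}

\begin{thm}[Classification]\label{clth}
Equivalence classes of simple braided module categories over $\cC$ are in
bijection with equivalence classes of admissible triples.

The category attached to $(t,\Gamma,\cN)$ is semisimple if and only if $\cN$ is
trivial over $\cS_t$. Hence the indecomposable semisimple braided module
categories are classified by the triples
$$
(t,\Gamma,\psi),\qquad t\in T/q^{2\La},\quad\Gamma\subset\Om_t,\quad
\psi\in H^2(\Gamma,\C^\times),
$$
up to the same equivalence.
\end{thm}

\begin{remark}
If $\Om_t=1$, the categories over $t$ are those of the finite list
(\ref{list}). This is always so for $GL(n)$. When both $\Gamma$ and $\cN$ are
non-trivial, we do not enumerate the $\Gamma$-equivariant structures on $\cN$;
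that question no longer involves the quantum group. Singular solutions of the
RE, and its twists by diagram automorphisms, fall outside (\ref{br}) and are
not treated.
\end{remark}

\section{Proof of the classification theorem}
Lemmas \ref{l-ann}--\ref{l-morita} replace braided module categories by module
categories over one monoidal category $\cH$. Lemmas
\ref{l-struct}--\ref{l-H} compute the relevant quotient of $\cH$. The last two
lemmas extract the classification.

Let $U=U_q(\g)$ have generators $E_i$, $F_i$, and $K_\gamma$ for
$\gamma\in\La$, with
$$
\Delta E_i=E_i\tp1+K_i\tp E_i,\qquad\Delta F_i=F_i\tp K_i^{-1}+1\tp F_i.
$$
The RE algebra $A$ is the locally finite part of $U$ under the left adjoint
action. It contains the centre $Z$ of $U$ and lies in the subalgebra $U'$
generated by $E_i$, $F_iK_i$, $K_{2\gamma}$. Both $A$ and $U'$ are left
coideals, so $\cC$ acts on their modules. The double braiding gives elements
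$\kappa_V\in\End(V)\tp A$ that satisfy (\ref{br}).

For $\tau\in T$ let $M(\tau)$ be the Verma module over $U'$ on whose generator
$K_{2\gamma}$ acts by $\tau(\gamma)q^{-2(\rho,\gamma)}$. We call $\tau$ its
highest weight and denote by $L(\tau)$ its simple quotient. Write
$\tau q^{2\nu}\geq\tau$ if $\nu$ is a sum of positive roots. For
$\al\in\Phi_\tau$ define $n_\al\in\Z$ by $\tau(\al)=q_\al^{2n_\al}$, so that
$s_\al\tau=\tau q^{-2n_\al\al}$. Call $\tau$ {\em dominant} if $n_\al\geq0$ on
$\Phi_\tau^+$, and {\em regular} if no $n_\al$ is zero. By Steinberg's theorem
\cite{St}, the centralizer of $\tau$ in $G$ is connected. So
$\Stab\tau\subset W$ is generated by the $s_\al$ with $\tau(\al)=1$.

We use four known facts, see \cite{JL1,JL2,J}, as well as \cite{KS} for (A1)
and \cite{DK} for the Shapovalov determinant that gives (A4). The case of
$GL(n)$ follows from that of $SL(n)$ by adjoining an $n$-th root of the quantum
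determinant.
\begin{itemize}
\item[(A1)] The matrix entries of the $\kappa_Y$, for simple $Y\in\cC$, define
an isomorphism of $U$-modules $\bigoplus_YY^*\tp Y\to A$.
\item[(A2)] $Z\cong\C[T]^W$ acts on $M(\tau)$ by evaluation at $\tau$. The
$Z$-module $\Hom_U(V,A)$ is finitely generated and projective, of rank equal to
the dimension of the zero weight space $V[0]$.
\item[(A3)] The annihilator of $M(\tau)$ in $A$ is generated by its
intersection with $Z$.
\item[(A4)] Over any extension field of $\C$, the maximal submodule of
$M(\tau)$ has a filtration $M^1\supset M^2\supset\cdots$ with
$\sum_i\mathrm{ch}\,M^i=\sum\mathrm{ch}\,M(s_\al\tau)$. The second sum is over
$\al\in\Phi^+_\tau$ with $n_\al>0$.
\end{itemize}

Let $\cA$ be the category with the same objects as $\cC$ and with
$$
\Hom_\cA(V,V')=\Hom_U(V,V'\tp A).
$$
These morphisms are the natural transformations $V\tp-\to V'\tp-$ of functors
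on $U$-modules. Therefore $\cA$ is a monoidal category containing $\cC$. It
acts on $U'$-modules too. The first lemma is a form of a theorem of \cite{BBJ}.

\begin{lemma}\label{l-ann}
Braidings on a module category over $\cC$ correspond bijectively to extensions
of the action to $\cA$.
\end{lemma}
\begin{proof}
For $f\in\Hom_\cC(V,V'\tp Y^*\tp Y)$ put
$$
\langle f\rangle_X=\mathrm{ev}_Y\circ\kappa_{Y,X}\circ f\colon\
V\tp X\to V'\tp X .
$$
By (A1), a morphism of $\cA$ is uniquely a sum of such expressions over simple
$Y$. They make sense for any braiding. The first relation in (\ref{br}) rewrites
$\langle f\rangle_{V''\tp X}$ in the same form. The two relations together give
$\kappa_{Y\tp Y',X}=c_{Y,Y'}^{-1}\kappa_{Y,X}c_{Y,Y'}\kappa_{Y',X}$, which by
rigidity does the same for a composite $\langle g\rangle\langle f\rangle$.
These rewriting rules involve only $\cC$, so they are the rules of $\cA$. Thus a
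braiding defines an action of $\cA$. Conversely, the $\kappa_V$ are
automorphisms in $\cA$ satisfying (\ref{br}).
\end{proof}

For $\chi\in T/W$ let $Z_\chi$ be the completion of $Z$ at $\chi$. Following
\cite{BG}, we call an object $\theta$ of the idempotent completion of
$\cA\t p_ZZ_\chi$ a {\em projective functor} with source $\chi$. The centre acts
on $\theta$ a second time, through its action on $V\tp X$. We call this the
left action. Since $\End\theta$ is finite over $Z_\chi$, the functor $\theta$
splits according to the generalized characters $\chi'$ of the left action. We
obtain categories $\cP(\chi',\chi)$ that form a $2$-category $\cP$. Projective
functors have left and right adjoints, because $\cC$ is rigid.

A braided module category decomposes under $Z=\End_\cA(\C)$ as
$\cM=\bigoplus_\chi\cM_\chi$. By Lemma \ref{l-ann}, it is the same thing as a
family of categories $\cM_\chi$ with an action of $\cP$. The ideals are the same
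in both descriptions, since projective functors are summands of objects of
$\cC$.

To study $\cP$ we deform category $\cO$. Let $S$ be the completed symmetric
algebra of $\La\tp\C$, with maximal ideal $\m$ and fraction field $\K$. Let $D$
be a complete local Noetherian $S$-algebra. Denote by $M_D(\tau)$ the Verma
module over $U'\tp D$ with highest weight
$\tau e\colon\gamma\mapsto\tau(\gamma)e^\gamma$. For a fixed coset $tq^{2\La}$,
let $\cO_D$ be the category of finitely generated weight modules over
$U'\tp D$ whose weights lie in $tq^{2\La}e$ and are bounded above.

The following formal properties depend only on the triangular decomposition and
the description of $Z$, see \cite{S1,Fi}. Each simple object has a projective
cover $P_D(\tau)$. It has a Verma flag with
$$
\bigl(P_D(\tau):M_D(\si)\bigr)=[M_k(\si):L_k(\tau)],
$$
where $k$ is the residue field of $D$. In particular, a projective object is
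determined by its Verma multiplicities. Base change preserves projectives. If
$P$ is projective and $N$ has a Verma flag, then $\Hom(P,N)$ is free over $D$
and commutes with base change.

By (A4), $L(\tau)$ occurs in $M(\si)$ if and only if $\tau$ is reached from
$\si$ by a descending chain of reflections in $W_t$. Thus $\cO_S$ splits
according to $W_t$-orbits, and $M_S(\tau)$ is projective for dominant $\tau$.
Over $\K$ all Verma modules are simple and projective. A projective functor
$\theta$ defines an operator on the free abelian group with basis $T$:
$$
[\theta]\tau=\sum_\si\bigl(\theta M(\tau):M(\si)\bigr)\,\si .
$$

\begin{lemma}\label{l-BG}
Let $\theta,\theta'$ have source $\chi$, and let $\tau$ be a dominant point
over $\chi$.
\begin{enumerate}
\item The map
$\Hom(\theta,\theta')\tp_{Z_\chi}\C\to\Hom(\theta M(\tau),\theta'M(\tau))$ is
bijective, and $\theta$ is determined by $[\theta]\tau$.
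\item The operator $[\theta]$ commutes with $W$. Both adjoints of $\theta$ have
the transposed operator; we denote them by $\theta^*$.
\item If $\tau$ is regular, then $\theta\mapsto\theta M_S(\tau)$ is an
equivalence onto the category of projective objects of $\cO_S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may take $\theta=V$ and $\theta'=V'$. The map is injective by (A3) and
the complete reducibility of $A$. Its source has dimension $\dim\Hom_T(V,V')$,
by (A2). The target has the same dimension, since $M(\tau)$ is projective and
$L(\tau)$ occurs in no other Verma module. Finally, $[\theta]\tau$ determines
the projective module $\theta M(\tau)$, and isomorphisms lift by Nakayama's
lemma.

(2) By (1) and Nakayama's lemma,
$$
\End_\cA(V)\tp_Z\K=\End\bigl(V\tp M_\K(\tau)\bigr)=\prod_\nu\End(V[\nu])\tp\K .
$$
Let $M'$ be the Verma module over $\K$ with highest weight $w(\tau e)$. It
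deforms $M(w\tau)$ and has the same central character as $M_\K(\tau)$, so this
algebra also acts on $V\tp M'$. That module is a sum of simple Verma modules,
with highest weights $w(\tau q^{2\nu}e)$ and multiplicity spaces
$V[w\nu]\tp\K$. Distinct $\nu$ give distinct central characters. Hence the
$\nu$-th factor acts unitally on $V[w\nu]\tp\K$. As $\dim V[w\nu]=\dim V[\nu]$,
an idempotent has the same rank on both spaces. So
$[\theta]w\tau=w[\theta]\tau$. The claim on adjoints follows from adjunction
over $\K$.

(3) The map $Z_\chi\to S$ given by $M_S(\tau)$ is now an isomorphism, so the
functor is fully faithful by (1). It remains to show that every $L(\si)$, with
$\si\in\tau q^{2\La}$, is a quotient of some $V\tp M(\tau)$. Choose dominant
$\nu,\nu'\in\La$ with $\tau q^{2\nu}=\si q^{2\nu'}$, and let $V_\nu$ denote the
simple module of highest weight $\nu$. There is a non-zero map
$M(\tau q^{2\nu})\to V_{\nu'}\tp L(\si)$. So it suffices to prove that
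$M(\tau q^{2\nu})$ is a summand of $V_\nu\tp M(\tau)$. Suppose
$w(\tau q^{2\mu})=\tau q^{2\nu}$, where $\mu$ is a weight of $V_\nu$ and
$w\in W_\tau$. Since $w\tau\leq\tau$ and $w\mu\leq\nu$, we get $w\tau=\tau$,
whence $w=1$. Thus $M(\tau q^{2\nu})$ is the only Verma subquotient in its
$W_\tau$-orbit, and it splits off.
\end{proof}

The lemma shows that $\cP(\chi',\chi)=0$ unless $\chi$ and $\chi'$ lie in one
$\widehat W$-orbit. A simple braided module category is therefore supported on
a single orbit. Fix an orbit and a regular dominant point $t$ in it. Let $\chi$
be the image of $t$ in $T/W$, and put $\cH=\cP(\chi,\chi)$ and $\Om=\Om_t$.

\begin{lemma}\label{l-morita}
The map $\cM\mapsto\cM_\chi$ is a bijection from the equivalence classes of
braided module categories supported on $\widehat Wt$ to those of module
categories over $\cH$. It matches the simple ones.
\end{lemma}
\begin{proof}
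Every central character $\chi'$ in the orbit is represented by a dominant
$\tau\in tq^{2\La}$. By Lemma \ref{l-BG}, there is a projective functor
$\theta_{\tau t}$ taking $M_S(t)$ to $M_S(\tau)$, and
\begin{equation}\label{wall}
[\theta^*_{\tau t}]\tau=\sum_{w\in\Stab\tau}wt,\qquad
\theta_{\tau t}\theta_{\tau t}^*\cong\mathrm{id}^{\oplus|\Stab\tau|}.
\end{equation}
Let $\cN$ be a module category over $\cH$. Consider the pairs $(\theta,X)$ with
$\theta\in\cP(\chi',\chi)$ and $X\in\cN$, and put
$$
\Hom\bigl((\theta,X),(\theta',X')\bigr)=\Hom_\cN(X,\theta^*\theta'X').
$$
Composition is defined by the counits of adjunction. After adding sums and
summands we get a module category $\widetilde\cN$ over $\cP$ with
$\widetilde\cN_\chi\simeq\cN$. If $\cN=\cM_\chi$, the module functor
$\widetilde\cN\to\cM$, $(\theta,X)\mapsto\theta X$, is fully faithful by
adjunction. It is essentially surjective by (\ref{wall}).

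The same formula extends every ideal of $\cM_\chi$ to an ideal of $\cM$. The
extension is unique: by (\ref{wall}), a morphism $f$ of $\cM_{\chi'}$ lies in an
ideal if and only if $\theta_{\tau t}^*f$ does.
\end{proof}

Identify $Z_\chi$ with $S$ by its action on $M_S(t)$. Then $a\in Z_\chi$ acts
on $M_S(wt)$ as the scalar $w(a)$. The indecomposable objects of $\cH$ are the
$\theta_w$, $w\in W_t\rtimes\Om$, defined by $\theta_wM_S(t)=P_S(w^{-1}t)$. If
$[\theta]t=\sum a_w\,w^{-1}t$, we call $\sum a_ww$ the {\em class} of $\theta$.
By Lemma \ref{l-BG}, the class is multiplicative and determines $\theta$.

By (A4), the class of $\theta_w$, $w\in W_t$, is $w$ plus lower terms in the
Bruhat order of $W_t$. The class of $\theta_s$ is $1+s$ for a simple reflection
$s$ of $W_t$, and that of $\theta_\om$ is $\om$ for $\om\in\Om$. Hence the
$\theta_\om$ are invertible, and
$$
\cH=\bigoplus_{\om\in\Om}\cH^0\theta_\om,
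$$
where $\cH^0$ is generated by the $\theta_s$.

Let $w_0$ be the longest element of $W_t$. By (A4), the module $M(w_0t)$ is
simple and occurs in each $M(wt)$, $w\in W_t$. It occurs only once, because all
Verma modules have polynomial growth with the same leading term. So the class
of $\theta_{w_0}$ is $\sum_{w\in W_t}w$, and $\cH^0$ takes $P=P_S(w_0t)$ to sums
of copies of $P$. Put
$$
\V=\Hom(P,-),\qquad R=S\tp_{S^{W_t}}S .
$$
The ring $R$ acts on modules with a flag of $M_S(wt)$, $w\in W_t$. Its first
factor acts through the centre and its second factor by scalars.

\begin{lemma}\label{l-struct}
One has $\End P=R$ and $\End\theta_s=S\tp_{S^s}S$. The functor
$\theta\mapsto\V\theta M_S(t)$ from $\cH^0$ to $R$-modules is fully faithful.
\end{lemma}
\begin{proof}
Each claim says that a map of reflexive $S$-modules is bijective. It suffices
to check this over the completion $D$ of $S_\p$, for every prime $\p$ of height
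one. The integral roots over the residue field of $D$ are the roots of $\Phi_t$
lying in $\p$. If there are none, the Verma modules are projective,
$R\tp_SD=\prod_{w\in W_t}D$, and the claims are clear.

Let $\p=(\al)$ with $\al\in\Phi_t$. The weights $wt$ fall into pairs
$\si>\si'=s_\al\si$. The ring $R\tp_SD$ is the product, over these pairs, of
copies of
$$
D_\al=\{(a,b)\in D\times D\mid a\equiv b\bmod\al\}.
$$
By (A4), a pair contributes two indecomposable projectives, $M_D(\si)$ and
$P_D(\si')$, with an exact sequence
$$
0\to M_D(\si)\to P_D(\si')\to M_D(\si')\to0 .
$$
The ring $\End P_D(\si')$ is a local subring of $D\times D$ containing $D_\al$,
so it equals $D_\al$. Comparing Verma multiplicities gives
$P\tp_SD=\bigoplus P_D(\si')$, which proves the first claim. Likewise
$\theta_sM_D(t)=P_D(st)$ if $s=s_\al$, while
$S\tp_{S^s}D=D\times D$ otherwise. This proves the second.

The functor $\V$ is bijective on morphisms out of $P_D(\si')$, by Yoneda's
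lemma. There are no non-zero morphisms from $M_D(\si)$ to $M_D(\si')$, before or
after applying $\V$. The exact sequence therefore reduces the remaining case to
the equality $\End M_D(\si)=D=\End\V M_D(\si)$.
\end{proof}

The left and right actions of $S^{W_t}$ on an object of $\cH^0\theta_\om$ differ
by $\om$, as one sees over $\K$. So the maximal ideal of $S^{W_t}$ generates a
tensor ideal of $\cH$. Let $\bar\cH=\cH\tp_SC$ be the quotient.

\begin{lemma}\label{l-H0}
The action on $P/\m P$, whose endomorphism ring is $C$, gives a monoidal
equivalence $\bar\cH^0\simeq\cS_t$.
\end{lemma}
\begin{proof}
For $\theta\in\cH^0$ consider the $R$-bimodule $\F\theta=\Hom(P,\theta P)$. An
element $r\in R$ acts on the left by precomposition and on the right through
$\theta(r)$. Since $\theta^*P$ is a sum of copies of $P$, the right $R$-module
$\F\theta$ is free, and the map
\begin{equation}\label{FV}
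\F\theta\tp_R\V N\to\V\theta N,\qquad f\tp g\mapsto\theta(g)f,
\end{equation}
is bijective for all $N$. In particular, $\F$ is monoidal.

We claim that $\F\theta_s\cong S\tp_{S^s}R$. By Lemmas \ref{l-BG}(1) and
\ref{l-struct}, the root $\al_s\in Z_\chi$ acts on $\theta_sM(t)$ by a non-zero
nilpotent operator. Every non-zero submodule of a Verma module contains a Verma
module. So the image of this operator has $M(w_0t)$ as a subquotient. Therefore
$\al_s$ acts non-trivially on the two-dimensional space
$\V\theta_sM(t)=\F\theta_s\tp_R\C$. By Nakayama's lemma, $\F\theta_s$ has a
right $R$-basis of the form $f,\al_sf$. The two actions of $S^s$ on $\theta_s$
coincide, and the claim follows.

Let $\theta,\theta'$ be products of functors $\theta_s$, and let $B,B'$ be the
corresponding products of the bimodules $S\tp_{S^s}S$. Then
$\F\theta\cong B\tp_SR=B\tp_{S^{W_t}}S$. As $S$ is flat over $S^{W_t}$, the
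functor $\F$ induces an $R$-linear map
$$
\Hom(\theta,\theta')\tp_SR\to\Hom(\F\theta,\F\theta')=\Hom(B,B')\tp_SR .
$$
Tensor it over $R$ with $\V M_S(t)=S$. By (\ref{FV}), the result is the
isomorphism of Lemma \ref{l-struct}. So both sides are free over the local ring
$R$, and the map itself is an isomorphism. Now reduce it modulo $\m$. By
Soergel's base change theorem \cite{S2}, $\Hom(B,B')\tp_SC$ is the space of
morphisms between the $C$-bimodules $B\tp_SC$ and $B'\tp_SC$.
\end{proof}

The associator of the invertible objects $\theta_\om$ is the $3$-cocycle
mentioned in the introduction. To compute it we let the base point vary. Let
$\mathcal X$ be the set of regular dominant points of $\widehat Wt$. For
$\tau,\tau'\in\mathcal X$ in one coset of $q^{2\La}$, choose a projective functor
$\theta_{\tau'\tau}$ together with an isomorphism
$\theta_{\tau'\tau}M_S(\tau)\cong M_S(\tau')$. By Lemma \ref{l-BG}, these
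functors are invertible, and the choices determine associative isomorphisms
\begin{equation}\label{comp}
\theta_{\tau''\tau'}\theta_{\tau'\tau}\cong\theta_{\tau''\tau}.
\end{equation}
For $\tau'=\tau q^{2\nu}$ and a root $\al\notin\Phi_\tau$, put
$$
d_\al(\tau',\tau)=(-q_\al)^{-h}\,\frac{x'-1}{x-1},\qquad
x=\tau(\al),\quad h=\langle\nu,\al^\vee\rangle,\quad x'=xq_\al^{2h}.
$$
Note that $d_{-\al}=d_\al$. If $\al\notin\Phi_\tau$ is a simple root of $\Phi$,
then $s_\al\tau$ and $s_\al\tau'$ again lie in $\mathcal X$.

\begin{lemma}\label{l-dyn}
For simple roots $\al$ of $\Phi$ outside $\Phi_\tau$, there are isomorphisms
$$
\varphi_\al\colon\theta_{\tau'\tau}\to\theta_{s_\al\tau',s_\al\tau}
$$
that are compatible with {\rm(\ref{comp})}, satisfy the braid relations, and obey
$\varphi_\al\varphi_\al\equiv d_\al$ modulo $\m$.
\end{lemma}
\begin{proof}
We recall the dynamical Weyl group of \cite{EV}, with the tensor factors
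interchanged. For generic $\tau$, the coefficient of the highest vector of
$M(\tau)$ identifies $\Hom(M(\tau q^{2\nu}),V\tp M(\tau))$ with $V[\nu]$. Let
$\tau=q^{2\la}$, with $\la\in\rho+\La$ sufficiently dominant. Embed $M(s_\al\tau)$
in $M(\tau)$ by a divided power of $F_\al$, and do the same for $\tau q^{2\nu}$.
Restriction of intertwiners to these submodules gives operators
$\mathsf A_\al(\tau)\colon V[\nu]\to V[s_\al\nu]$. They are rational functions of
$x=\tau(\al)$, depend only on the action of the corresponding $U_{q_\al}(sl(2))$,
and satisfy the braid relations.

Restriction commutes with the morphisms of $\cA$ and with composition of
intertwiners. By Zariski density, so do the rational operators $\mathsf A_\al$.
If $E_\al v=0$ and $h=\langle\nu,\al^\vee\rangle$, then
$\mathsf A_\al v=q_\al^hF_\al^{(h)}v$. On the two-dimensional module, with
$v_-=F_\al v_+$, one finds
$$
\mathsf A_\al v_+=q_\al v_-,\qquad
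\mathsf A_\al v_-=-\frac{x-1}{x-q_\al^2}\,v_+ .
$$
Hence $\mathsf A_\al(s_\al\tau)\mathsf A_\al(\tau)=d_\al^{-1}$ on this module.
By composition the same holds on its tensor powers, and so on every $V$.

Now take $\tau,\tau'=\tau q^{2\nu}$ in $\mathcal X$. Identify the completed local
rings of $T$ at $\tau$ and $s_\al\tau$ through $T/W$, and call them $S$. Then
$$
\Hom(\theta_{\tau'\tau},V)\tp_S\K=V[\nu]\tp\K,\qquad
\Hom(\theta_{s_\al\tau',s_\al\tau},V)\tp_S\K=V[s_\al\nu]\tp\K .
$$
By Yoneda's lemma, $\mathsf A_\al$ is precomposition with the inverse of an
isomorphism $\varphi_\al$ defined over $\K$. All the required identities hold
over $\K$. It remains to see that $\varphi_\al$ is an isomorphism over $S$. Its
source and target are isomorphic by Lemma \ref{l-BG}, so the question is whether
a certain element of $\K^\times$ is a unit of $S$.

Suppose first that $\nu$ is dominant, and take $V=V_\nu$. By Lemma
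\ref{l-BG}(3), $\Hom(\theta_{\tau'\tau},V)=V[\nu]\tp S$. An intertwiner
$M_S(s_\al\tau')\to V\tp M_S(s_\al\tau)$ involves only the weights of $V$ between
$s_\al\nu$ and $\nu$, which form an $\al$-string. It is recovered from its
leading coefficient by dividing by elements $\tau(\al)e^\al-q_\al^{2j}$. These
are units, because $\al\notin\Phi_\tau$. So
$\Hom(\theta_{s_\al\tau',s_\al\tau},V)=V[s_\al\nu]\tp S$. The operator
$\mathsf A_\al=q_\al^hF_\al^{(h)}$ matches these two lattices, as required.

In general, some point of $\mathcal X$ is reached from both $\tau$ and $\tau'$ by
dominant translations. Compatibility with (\ref{comp}) completes the proof.
\end{proof}

\begin{lemma}\label{l-cocycle}
There are isomorphisms $\theta_\om\theta_{\om'}\cong\theta_{\om\om'}$, for
$\om,\om'\in\Om$, that are associative modulo $\m$.
\end{lemma}
\begin{proof}
We work modulo $\m$, with pairs of points of
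$\mathcal X_t=\mathcal X\cap tq^{2\La}$. An element $\om\in\Om$ has no inversions
in $\Phi_t$. So a reduced word for $\om$ in $W$ defines isomorphisms
$\varphi_\om\colon\theta_{\tau'\tau}\to\theta_{\om\tau',\om\tau}$, and they do
not depend on the word. Multiplying by one simple reflection at a time, we get
\begin{equation}\label{coc}
\varphi_\om\varphi_{\om'}=\varphi_{\om\om'}\prod_{\al\in N(\om,\om')}d_\al,
\qquad N(w,w')=\{\al>0\mid w'\al<0,\ ww'\al>0\}.
\end{equation}
The product is a $2$-cocycle on $\Om$. Its values lie in the group $\mathcal Z$
of functions $z\colon\mathcal X_t\times\mathcal X_t\to\C^\times$ such that
$z(\tau'',\tau')z(\tau',\tau)=z(\tau'',\tau)$. We show that it is a coboundary.

The group $q^\Q$ is divisible, so it has a complement in $\C^\times$. Write
$t=t_0q^{2\la}$, where $\la\in\La\tp\Q$ and $t_0$ takes values in this
complement. Let $G_0$ be the centralizer of $t_0$ in $G$. It is connected, its
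root system is $\Phi_0=\{\al\mid t(\al)\in q^\Q\}$, and its Weyl group $W_0$
contains $\Om$.

For each root length there is a function
$F\colon\C^\times\setminus q_\al^{2\Z}\to\C^\times$ with $F(x^{-1})=F(x)$ and
$$
\frac{F(x')}{F(x)}=
\begin{cases}
d_\al,&x\in q^\Q,\\
(-1)^hd_\al,&x\notin q^\Q,
\end{cases}
\qquad x'=xq_\al^{2h}.
$$
Indeed, the displayed rule determines $F$ up to a constant on each coset of
$q_\al^{2\Z}$, and it is invariant under $x\mapsto x^{-1}$. So we need only check
that its right-hand side is $1$ when $x'=x^{-1}$. In that case
$x=\epsilon q_\al^{-h}$ with $\epsilon=\pm1$, and $d_\al=-\epsilon(-1)^h$. If
$x\in q^\Q$, then $\epsilon=1$ and $h$ is odd, so $d_\al=1$. Otherwise
$\epsilon=-1$ and $(-1)^hd_\al=1$.

Choose a square root $f$ of $F$ with $f(x^{-1})=f(x)$, and put
$m_\al=f(x')/f(x)\in\mathcal Z$. The coboundary of
$\om\mapsto\prod_{\al>0,\,\om\al<0}m_\al$ is
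$\prod_{\al\in N(\om,\om')}m_\al m_{-\al}$. Embed $T$ in $\mathcal Z$ by
$a(\tau q^{2\nu},\tau)=a(\nu)$. The function $(-1)^h$ then becomes
$\al^\vee(-1)$, and the cocycle in (\ref{coc}) is cohomologous to
\begin{equation}\label{tits}
\prod_{\al\in N(\om,\om')\setminus\Phi_0}\al^\vee(-1).
\end{equation}

The product of $\al^\vee(-1)$ over all of $N(w,w')$ is the cocycle of the Tits
section of $N_G(T)\to W$. This is \cite[Lemma 2.1.A]{LS}, and its proof is that
of (\ref{coc}). Likewise, the product over $N(w,w')\cap\Phi_0$ is the cocycle of
the Tits section of $N_{G_0}(T)\to W_0$. But $N_{G_0}(T)$ is the preimage of
$W_0$ in $N_G(T)$. The two cocycles therefore define the same extension of $W_0$,
and their ratio (\ref{tits}) is a coboundary.

After multiplying by elements of $\mathcal Z$, we thus have
$\varphi_\om\varphi_{\om'}=\varphi_{\om\om'}$, and the $\varphi_\om$ remain
compatible with (\ref{comp}). Since $\theta_\om=\theta_{\om^{-1}t,t}$, the
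composites
$$
\theta_\om\theta_{\om'}\xrightarrow{\ \varphi_{\om'^{-1}}\tp1\ }
\theta_{(\om\om')^{-1}t,\,\om'^{-1}t}\;\theta_{\om'^{-1}t,\,t}
\cong\theta_{\om\om'}
$$
are the required associative isomorphisms.
\end{proof}

\begin{lemma}\label{l-H}
There is a monoidal equivalence $\bar\cH\simeq\cS_t\rtimes\Om$.
\end{lemma}
\begin{proof}
Let $\cH/\m$ be the quotient of $\cH$ by the right action of $\m$. It is a left
module category over $\bar\cH$. By Lemma \ref{l-cocycle}, right multiplication
by the $\theta_\om$ is an action of $\Om$ on it by module functors. Comparison
of classes shows that the objects $\theta_{w_0}\theta_\om$ span a module
subcategory. They are permuted simply transitively by $\Om$, and there are no
non-zero morphisms between distinct ones.

Pass to the orbit category, with morphisms $\bigoplus_\om\Hom(X,Y\theta_\om)$.
It is a module category over $\bar\cH$ with one indecomposable object. Its
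restriction to $\bar\cH^0$ is the category of sums of copies of $P/\m P$. So the
functor of Lemma \ref{l-H0} extends to a monoidal functor from $\bar\cH$ to
$C$-bimodules.

The image of $\theta_\om$ is invertible, and its two $C$-actions differ by $\om$.
Hence it is the twisted bimodule $C_\om$. Now $\cS_t\rtimes\Om$ is the category
of $\Om$-graded bimodules whose component of degree $\om$ lies in
$\cS_t\tp_CC_\om$. Recording degrees, we get a monoidal functor
$\bar\cH\to\cS_t\rtimes\Om$. It is an equivalence in degree $1$, and hence in
every degree.
\end{proof}

\begin{lemma}\label{l-cliff}
The simple module categories over $\cH$ are those induced from
$\cS_t\rtimes\Gamma$ to $\cS_t\rtimes\Om$, starting from an admissible triple
$(t,\Gamma,\cN)$. The pair $(\Gamma,\cN)$ is unique up to equivalence and
conjugation by $\Om$.
\end{lemma}
\begin{proof}
Let $\cN'$ be a simple module category over $\cH$. The maximal ideal of
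$S^{W_t}$ generates an ideal of $\cN'$. That ideal is proper, because its
generators act on each object by central nilpotent endomorphisms. So it is zero,
and the action factors through $\bar\cH\simeq\cS_t\rtimes\Om$. Any non-zero
object generates $\cN'$, so there are finitely many indecomposable objects.

Choose a maximal ideal of $\cN'$ as a module category over $\cS_t$. Its
$\Om$-translates have zero intersection, and distinct translates are comaximal.
By the Chinese remainder theorem and idempotent completeness, $\cN'$ is a direct
sum of simple module categories over $\cS_t$, permuted transitively by $\Om$.
Let $\cN$ be one of them and $\Gamma$ its stabilizer. Then $\cN'$ is induced from
$\cN$. Another choice of summand conjugates the pair.

Conversely, an ideal of an induced category is a sum of these simple summands,
and it is $\Om$-stable. So the induced category is simple.
\end{proof}

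Lemmas \ref{l-morita} and \ref{l-cliff} prove the first part of Theorem
\ref{clth}.

\begin{lemma}\label{l-ss}
The category $\cM$ attached to $(t,\Gamma,\cN)$ is semisimple if and only if
$\cN$ is trivial over $\cS_t$. In that case $\cM_{\chi'}=0$ for all non-regular
$\chi'$.
\end{lemma}
\begin{proof}
If $\cM$ is semisimple, the nilpotent element $\al_s\in C$ acts by zero on each
object of $\cN$. Then multiplication by $\al_s$ in the middle factor of
$B_sB_s=C\tp_{C^s}C\tp_{C^s}C$ acts by zero too. In the decomposition
$B_sB_s\cong B_s\oplus B_s$ given by $C=C^s\oplus\al_sC^s$, one matrix entry of
this operator is the identity of $B_s$. So every $B_s$ acts by zero, and
simplicity gives $\cN=\Vect$.

Conversely, let $\cN$ be trivial. Then $\cM_\chi$ is semisimple, and $\theta_w$
acts on it by zero for $1\neq w\in W_t$. Let $\tau\in tq^{2\La}$ be a dominant
point over $\chi'$. If $\tau$ is regular, $\theta_{\tau t}$ is invertible and
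$\cM_{\chi'}\simeq\cM_\chi$. Otherwise, the class of
$\theta_{\tau t}^*\theta_{\tau t}$ is the sum of the elements of the non-trivial
group $\Stab\tau\subset W_t$. This functor has a summand $\theta_w$ with
$w\neq1$, whose class already contains $1$, by (A4). So the identity functor is
not a summand, and $\theta_{\tau t}^*\theta_{\tau t}$ acts by zero. By adjunction
so does $\theta_{\tau t}$. Now (\ref{wall}) gives $\cM_{\chi'}=0$.
\end{proof}

An extension of the trivial action of $\cS_t$ to $\cS_t\rtimes\Gamma$ is an
action of $\Gamma$ on $\Vect$. Such actions are classified by
$H^2(\Gamma,\C^\times)$. Theorem \ref{clth} is proved.

\section{Structure of solutions}
We first realize the semisimple categories with $\Gamma=1$. As before,
$\mathcal X_t$ is the set of regular dominant points of $tq^{2\La}$.

\begin{propn}\label{p-fusion}
The braided module category $\cL_t$ attached to $(t,1,\Vect)$ consists of the
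finite direct sums of the modules $L(\tau)$, $\tau\in\mathcal X_t$. The
multiplicity of $L(\si)$ in $V\tp L(\tau)$ equals
\begin{equation}\label{fus}
\sum_{w\in W_t}\det(w)\dim V[\nu_w],\qquad\text{where}\quad
w\si=\tau q^{2\nu_w}.
\end{equation}
If $\Om_t=1$, then $\cL_t$ is the only indecomposable semisimple braided module
category supported on $\widehat Wt$.
\end{propn}
\begin{proof}
Take $t$ regular and dominant. For $1\neq y\in W_t$ there is a simple reflection
$s$ with $\theta_s\theta_y\cong\theta_y\oplus\theta_y$, since this holds for
Soergel bimodules. So the character $\det$ vanishes on the class of $\theta_y$.
Its value on the class of $\theta\in\cH^0$ is therefore the number of identity
summands of $\theta$. It follows that
$$
\Hom\bigl(\theta M(t),\theta_sL(t)\bigr)
=\Hom\bigl(\theta_s\theta M(t),L(t)\bigr)=0
$$
for all $\theta\in\cH$. Hence $\theta_sL(t)=0$.

Let $\cM$ consist of the summands of the modules $V\tp L(t)$. Then $\cM_\chi$ is
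semisimple, with simple objects $\theta_\om L(t)=L(\om^{-1}t)$. By Lemma
\ref{l-morita}, $\cM=\cL_t$. By Lemma \ref{l-ss}, its simple objects are the
$\theta_{\tau t}L(t)=L(\tau)$, $\tau\in\mathcal X_t$.

The multiplicity of $L(\si)$ in $V\tp L(\tau)$ is the number of summands
$\theta_{\si\tau}$ of $V$. This is the number of summands $M(\si)$ of
$V\tp M(\tau)$, and the character $\det$ computes it as (\ref{fus}). The last
assertion is a special case of Theorem \ref{clth}.
\end{proof}

For $GL(n)$ the classification takes the shape of a Jordan normal form, with
eigenvalues in $E=\C^\times/q^{2\Z}$.

\begin{propn}
Let $G=GL(n)$. Simple braided module categories over $\cC$ are in bijection with
the families of partitions $(\pi_x)_{x\in E}$ such that $\sum_x|\pi_x|=n$. For
$|q|\neq1$ they are therefore in bijection with the semistable vector bundles of
rank $n$ and degree $0$ on the elliptic curve $E$. The semisimple categories
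correspond to direct sums of line bundles.
\end{propn}
\begin{proof}
Here $T/\widehat W$ is the $n$-th symmetric power of $E$. If $x$ occurs $n_x$
times in $t$, then $W_t$ is the product of the symmetric groups of degrees
$n_x$. It is the whole stabilizer of the coset, so $\Om_t=1$. The two-sided cells
of a symmetric group are indexed by partitions, and the groups
$\mathcal G_{\mathbf c}$ are trivial. We normalize the indexing so that the cell
$\{1\}$ corresponds to $(1,\ldots,1)$. Now apply Theorem \ref{clth} and
(\ref{list}). By Atiyah's theorem \cite{At}, a semistable bundle of degree $0$ is
uniquely a sum of indecomposable bundles of degree $0$, and these are
classified by their rank and a point of $E$.
\end{proof}

Here are some examples.
\begin{enumerate}
\item
Let $G=SL(2)$ and $t=\mathrm{diag}(z,z^{-1})$. The group $\widehat W$ is
generated by $z\mapsto qz$ and $z\mapsto z^{-1}$. If $z^2\notin q^\Z$, there is
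one simple category, whose fusion graph is an infinite line. For
$z=\pm q^{1/2}$ one has $W_t=1$ and $\Om_t=\Z/2$. There are then two, with graphs
a line and a half-line ending in a loop. For $z=\pm1$ there are also two. One is
$\cC$ itself, and the other is not semisimple.
\item
Let $t_0\in T$ satisfy $t_0(\al)\notin q^\Q\setminus\{1\}$ for all roots $\al$.
Let $G_0$ be its centralizer and $\rho_0$ the half-sum of the positive roots of
$G_0$. For $t=t_0q^{2\rho_0}$, formula (\ref{fus}) is the Brauer--Klimyk rule
for $G_0$. So $\cL_t$ has the fusion rules of equivariant vector bundles on the
conjugacy class $G/G_0$, as in \cite{M2}.
\item
Let $G=Sp(2n)$, $n\geq2$, and $t=q^{2\la}$ with $\la\in(\frac12+\Z)^n$. Then
$\Phi_t$ is the system of short roots, and $\Om_t=\Z/2$. We get two semisimple
categories, although $\Phi_t$ is not the root system of a subgroup of $G$
containing $T$.
\item
Let $X$ be a finite-dimensional irreducible $A$-module, for instance the
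character defined by an invertible matrix from \cite{M1}, cf.\ \cite{KS}. The
summands of the modules $V\tp X$ form a braided module category. An ideal of it
is proper exactly when it meets $\End X=\C$ trivially. So there is a unique
maximal ideal, and $X$ determines one of the categories of Theorem \ref{clth}.
\end{enumerate}

\begin{remark}
For a non-zero object $X$ of a braided module category, the space
$\bigoplus_YY\tp\Hom(Y\tp X,X)$ is a $U$-module algebra with finite
multiplicities and a quantum moment map from $A$. Conversely, the finitely
generated equivariant projective modules over such an algebra form a braided
module category, \cite{BBJ}. Invariant ideals of the algebra correspond to
ideals of this category. In the language of equivariant quantization, Theorem
\ref{clth} thus classifies, up to equivariant Morita equivalence, all such
algebras without proper non-zero invariant ideals. These are the quantum
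homogeneous spaces with a group-valued moment map.
\end{remark}

\end{document}
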